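# Counting parameters: Zygmund's conjecture for semialgebraic bases, and the $L^p$ norm of every translation-invariant basis of rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zygmund's conjecture, the weak $L\log^{k-1}L$ estimate for $k$-parameter families of rectangles in $\mathbb R^n$, for all $k$ and $n$ when the side lengths are semialgebraic or monomial. We determine the sharp weak type for every group of diagonal dilations. For an arbitrary translation-invariant family of rectangles, we compute the $L^p$ norm of the maximal operator up to a dimensional constant, and show that it always grows like an integer power of $1/(p-1)$. As an application, singular integrals adapted to a $k$-parameter dilation group have $L^p$ norms $O(\max(p,p')^k)$.

## 1. Introduction

Let $\mu(f)$ be the decreasing rearrangement of $|f|$. Let $\mathsf Cg(t)=t^{-1}\int_0^tg$, and let $\mathsf S=\mathsf C+\mathsf C^*$ be the Calderón operator. Sukochev, Tulenov and Zanin [STZ] proved the optimal estimate $\mu(H^{\otimes n}f)\lesssim \mathsf S^n\mu(f)$ for the multiple Hilbert transform. Thus each parameter costs one logarithm.

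For a tensor product, the upper bound follows by iteration. The underlying question goes back to Zygmund: what happens when the $n$ scales are tied together by $k<n$ parameters? Iteration sees only the number $n$.

All rectangles below are axis-parallel. A rectangle has *shape* $a\in\mathbb R^n$ if its sides are $2^{-a_1},\dots,2^{-a_n}$. For nonempty $\Lambda\subset\mathbb R^n$, let $M_\Lambda f(x)$ be the supremum of the means of $|f|$ over rectangles that contain $x$ and have shape in $\Lambda$. Consider the estimate
$$|\{M_\Lambda f>\lambda\}|\le C\int\frac{|f|}{\lambda}\log^{k-1}\Big(e+\frac{|f|}{\lambda}\Big).\tag{$Z_k$}$$
We say that $M_\Lambda$ is *no better than* $(Z_k)$ if the logarithmic factor can be replaced by a nondecreasing function $w(|f|/\lambda)$ only when $w(t)\gtrsim\log^{k-1}t$ for large $t$.

### Previous results

The strong maximal operator satisfies $(Z_n)$ [JMZ]. Zygmund conjectured $(Z_k)$ whenever the $n$ sides are nondecreasing functions of $k$ parameters.

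- Zygmund [Z] treated rectangles with at most $k$ different side lengths.
- Córdoba [C] proved the conjecture for sides $(s,t,\Phi(s,t))$.
- Soria [So] disproved it for general monotone functions. See also [R1].
- Martikainen [M], following an approach of Rey [R2], recently proved it for sides $(s_1,\dots,s_k,\Phi(s_1,\dots,s_k))$. This saves one logarithm when $n=k+1$.

To my knowledge, the conjecture was open in higher codimension even for monomials. For the sides $(s,t,st,s^2t)$ in $\mathbb R^4$, the codimension-one theorem gives $L\log^2L$, while the conjecture predicts $L\log L$.

For arbitrary $\Lambda\subset\mathbb R^2$, Stokolos [St1] showed that the sharp weak type is $(Z_1)$ or $(Z_2)$. Hagelstein and Stokolos [HS] conjectured that an integer exponent is sharp in every dimension. This is false: [M] gives a basis whose sharp weak type is $L\log L\log\log L$.

### New results

**Theorem 1 (Zygmund's conjecture).** Let $\Phi_1,\dots,\Phi_n:(0,\infty)^k\to(0,\infty)$ be nondecreasing in each variable. Suppose that they are all semialgebraic (for example, polynomials or rational functions), or all monomials with real exponents. Then the maximal operator $M$ over rectangles with sides $\Phi_1(t),\dots,\Phi_n(t)$ satisfies $(Z_k)$. Moreover, $\mu(Mf)\lesssim\mathsf C^k\mu(f)$.

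**Theorem 2 (dilation groups).** Let $V\subset\mathbb R^n$ be a linear subspace of dimension $k$.

1. If $V$ contains a nonzero vector with nonnegative entries, then $M_V$ satisfies $(Z_k)$ and is no better.
2. Otherwise $M_V$ satisfies $(Z_{k+1})$ and is no better.

The constants in the upper bounds depend only on $n$.

Next we define the number of parameters of an arbitrary $\Lambda$. An *$N$-grid* is a partition of each factor of $\mathbb Z^n$ into at most $N$ intervals. Its *cells* are the products of these intervals. Put $\Lambda^\flat=\{\lfloor a\rfloor:a\in\Lambda\}\subset\mathbb Z^n$ and
$$\kappa_\Lambda(N)=\max_{N\text{-grids}}\#\{\text{cells meeting }\Lambda^\flat\}.$$
The *rank* of $\Lambda$ is the largest size of a set $J$ of coordinates such that, for every integer $N$, the projection of $\Lambda^\flat$ to $\mathbb Z^J$ meets $N^{|J|}$ cells of some $N$-grid.

**Theorem 3 (all translation-invariant bases).** Let $\Lambda\subset\mathbb R^n$ have rank $r\in\{0,\dots,n\}$. For $1<p\le2$ and $p'=p/(p-1)$,
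$$\|M_\Lambda\|_{L^p\to L^p}\approx_n\kappa_\Lambda(p')\approx_\Lambda(p')^{r}.$$
Moreover, $M_\Lambda$ satisfies $(Z_{r+1})$ and, if $r\ge1$, is no better than $(Z_r)$.

So integrality fails for the weak type but always holds for the strong type.

Finally, let $A:\mathbb R^k\to\mathbb R^n$ be linear and injective, with range $V$. Call a set $J$ of coordinates *basic* if $V$ projects bijectively onto $\mathbb R^J$. Write $\xi^J=\prod_{j\in J}\xi_j$ and $2^{-a}\xi=(2^{-a_j}\xi_j)_j$. Let $T$ be the Fourier multiplier with symbol
$$\sum_{m\in\mathbb Z^k}\sigma_m(2^{-Am}\xi),\qquad \sigma_m(\xi)=\sum_{J\text{ basic}}\xi^J\eta_{m,J}(\xi),$$
where the $\eta_{m,J}$ are bounded in the Schwartz class. These are smooth singular integrals of the type whose $L^p$ boundedness was proved by Ricci and Stein [RS]. The case $A=\mathrm{Id}$ includes $H^{\otimes n}$.

**Theorem 4.** We have $\|T\|_{L^p\to L^p}\lesssim\max(p,p')^k$ for $1<p<\infty$. The exponent $k$ is optimal for every $A$. For simple functions $f$ and all $t>0$,
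$$\int_0^t\mu(Tf)\lesssim\int_0^t\mathsf S^k\mu(f).$$

This extends the upper estimate of [STZ], in integrated form, to all dilation groups. We do not prove the pointwise form for $T$.

## 2. Preliminaries

Write $[n]=\{1,\dots,n\}$, $\mathbf 1=(1,\dots,1)$, and $\langle f\rangle_R$ for the mean of $f$ over $R$.

Translating $\Lambda$ conjugates $M_\Lambda$ by a dilation, and so affects none of our inequalities. If $\Lambda$ lies within $\ell^\infty$-distance $D$ of $\Lambda'$, then $M_\Lambda\le4^{nD}M_{\Lambda'-D\mathbf 1}$. Hence $(Z_k)$ passes to bounded neighbourhoods. It also passes to finite unions.

**Dyadic reduction.** Fix a dyadic system on each axis. Let $E^j_i$ average in $x_j$ over dyadic intervals of length $2^{-i}$. Put
$$E_a=\prod_jE^j_{\lfloor a_j\rfloor},\qquad M^d_\Lambda f=\sup_{a\in\Lambda}E_a|f|.$$
By the one-third trick, an interval of length $2^{-a}$ lies in an interval of length $2^{2-\lfloor a\rfloor}$ from one of two fixed dyadic systems. So $M_\Lambda$ is dominated by $2^n$ operators $M^d_{\Lambda-2\cdot\mathbf 1}$. Conversely, $M_\Lambda\ge2^{-n}M^d_{\Lambda+\mathbf 1}$. It therefore suffices to study $M^d_\Lambda$.

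For upper bounds, monotone convergence lets us consider finitely many shapes or rectangles. By Jensen's inequality we may then assume that $f$ is a *step function*: nonnegative, compactly supported, and constant on dyadic cubes of some side $2^{-L}$ smaller than all sides involved.

The dyadic strong maximal operator $M_s$ has $L^p$ norm at most $(p')^n$. Consequently, for every measurable set $D$,
$$\Big|\bigcup\{R\text{ dyadic}:|R\cap D|\ge|R|/2\}\Big|\le4^{n+1}|D|.\tag{2.1}$$

**Selection** [CF]. Every finite family $\mathcal R$ of dyadic rectangles has a subfamily $\mathcal S$ such that, with $H=\sum_{R\in\mathcal S}1_R$,
$$\Big|\bigcup\mathcal R\Big|\lesssim_n\sum_{\mathcal S}|R|,\qquad\int H^q\lesssim_{n,q}\sum_{\mathcal S}|R|\quad(1<q<\infty).\tag{2.2}$$
Indeed, go through $\mathcal R$ and keep a rectangle if less than half of it is covered by those already kept. The first bound follows from (2.1). The second follows by duality from $\int Hg\le2\int_{\bigcup\mathcal S}M_sg$.

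**Kolmogorov's inequality.** A nonnegative martingale $(Y_s)$ with mean $y$ satisfies
$$\mathbb E\sup_sY_s^\gamma\le\frac{y^\gamma}{1-\gamma}\qquad(0<\gamma<1).\tag{2.3}$$

## 3. The upper bounds in Theorem 2

Assume first that $V$ contains a vector $v$ with all $v_j>0$. Put
$$U=\{(a_j/v_j)_j:a\in V\}.$$
This is a $k$-dimensional subspace containing $\mathbf 1$. For each dyadic rectangle $R$ occurring in $M_V^d$, fix $u\in U$ such that $R$ has shape $(\lfloor v_ju_j\rfloor)_j$. Let $f$ be a step function that is positive on all rectangles considered.

Here is the idea. We factor $f/\langle f\rangle_R$ into $n$ densities, one for each direction. A projection of their logarithms gives $R$ a label at each point $x\in R$. Only about $\log^{k-1}f(x)$ labels are available at $x$. We show that, in total, coincidences of labels are no more frequent for $f\,dx$ than overlaps are for Lebesgue measure.

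The factorization is the causal conditioning of information theory (Marko, Massey). The projection is suggested by de Bruijn's multigrid construction.

### 3.1. Factorization

The *digit* $(j,i)$ of $x$ records which half of its dyadic interval of length $2^{1-i}$ contains $x_j$. Give this digit the *time*
$$\mathsf t(j,i)=i/v_j-u_j.$$
On $R$, the digits with $\mathsf t\le0$ are fixed, and the others are independent fair bits. Order the digits by time, breaking ties by $j$.

For a digit $e$ with $\mathsf t(e)>0$, define on $R$
$$p_e=\frac{\mathbb E[f\mid\text{digits}\preceq e]}{\mathbb E[f\mid\text{digits}\prec e]}.$$
Then $p_e$ is positive, depends only on the digits $\preceq e$, and has mean one in the digit $e$. All but finitely many $p_e$ equal $1$. For $B\subset[n]$ and $0\le s\le\infty$, put
$$\phi_{B,s}=\prod_{j\in B,\ 0<\mathsf t(j,i)\le s}p_{(j,i)},\qquad\phi_B=\phi_{B,\infty},\qquad\phi_j=\phi_{\{j\}}.$$
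Thus $f=\langle f\rangle_R\,\phi_1\cdots\phi_n$ on $R$.

Let $\mathbb E^C_s$ average over all digits $(j,i)$ with $j\in C$ and $\mathsf t(j,i)>s$. Then
$$\mathbb E^C_s\phi_B=\phi_{B,s}\qquad(B\subset C).\tag{3.1}$$
To see this, average over the digits one at a time, latest first. When we reach $e$, the only remaining factor that can depend on $e$ is $p_e$, which has mean one. In particular, $\langle\phi_B\rangle_R=1$.

### 3.2. Two rectangles

Let $R'$ be a second rectangle meeting $R$, and mark its data with primes. Put $d=u'-u\in U$, so that $\mathsf t'(j,i)=\mathsf t(j,i)-d_j$. For $s\ge0$, let $\mathbb Q_s$ average over all digits with $\mathsf t>s$ and $\mathsf t'>0$. This operator acts on functions on $R\cap R'$, and $\mathbb Q_0$ is the mean over $R\cap R'$.

**Lemma 5.** Let $s\ge0$ and $[n]=A\sqcup B$, with $d_j\ge s$ on $A$ and $d_j\le s$ on $B$. Then $\mathbb Q_s(\phi'_A\phi_B)=\phi_{B,s}$ on $R\cap R'$.

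*Proof.* Let $\tilde{\mathsf t}=\min(\mathsf t-s,\mathsf t')$. It equals $\mathsf t'$ in the directions $A$ and $\mathsf t-s$ in the directions $B$. The operator $\mathbb Q_s$ averages over the digits with $\tilde{\mathsf t}>0$, and $\phi_{B,s}$ does not depend on them. We have
$$\phi'_A\phi_B=\phi_{B,s}\prod_{\tilde{\mathsf t}(e)>0}q_e,$$
where $q_e=p_e'$ in the directions $A$ and $q_e=p_e$ in the directions $B$.

Order the digits by $\tilde{\mathsf t}$, again breaking ties by $j$. Each $q_e$ is defined using a clock that attains the minimum at $e$, and $\tilde{\mathsf t}$ never exceeds either clock. Hence $q_e$ depends only on $e$ and on digits that precede $e$ in the new order. Now average, latest digit first. ∎

The next lemma is the main estimate. Its point is that $g$ does not depend on $R'$.

**Lemma 6.** Let $\emptyset=A_0\subsetneq A_1\subsetneq\dots\subsetneq A_r\subset[n]$ and $B_l=[n]\setminus A_l$. Let $0<\varepsilon_1<\dots<\varepsilon_r<1$. There is a function $g\ge0$ on $R$, with $\langle g\rangle_R\le C(\varepsilon_1,\dots,\varepsilon_r)$, that has the following property.

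Suppose that $d_j=s_l$ on $A_l\setminus A_{l-1}$, where $s_1>\dots>s_r\ge0$, and that $d_j\le0$ on $B_r$. Put $\rho_l=\phi_{A_l\setminus A_{l-1}}/\phi'_{A_l\setminus A_{l-1}}$. Then
$$\mathbb Q_0\Big(\phi'_{A_r}\phi_{B_r}\prod_{l=1}^r\rho_l^{\varepsilon_l}\Big)\le g\quad\text{at every point of }R\cap R'.$$

*Proof.* Set $\varepsilon_{r+1}=1$, $s_{r+1}=0$ and $\gamma_l=\varepsilon_l/\varepsilon_{l+1}\in(0,1)$. Define on $R$
$$g_0=\phi_{[n]},\qquad Y_{l,s}=\frac{\mathbb E_s^{B_{l-1}}g_{l-1}}{\phi_{B_l,s}},\qquad g_l=\phi_{B_l}\sup_{s\ge0}Y_{l,s}^{\gamma_l},\qquad g=\mathbb E_0^{B_r}g_r.$$
By (3.1), the denominator of $Y_{l,s}$ equals $\mathbb E_s^{B_{l-1}}\phi_{B_l}$. So $(Y_{l,s})_s$ is a martingale for the probability measure $\phi_{B_l}dx/|R|$, with mean $\langle g_{l-1}\rangle_R$. By (2.3),
$$\langle g_l\rangle_R\le(1-\gamma_l)^{-1}\langle g_{l-1}\rangle_R^{\gamma_l}.$$
This bounds $\langle g\rangle_R$.

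Put $P_l=\phi'_{A_l}\phi_{B_l}$ and $F_l=P_l\prod_{i\le l}\rho_i^{\varepsilon_i/\varepsilon_{l+1}}$. Since $P_{l-1}=P_l\rho_l$, we have
$$F_0=g_0,\qquad F_l=P_l^{1-\gamma_l}F_{l-1}^{\gamma_l}.$$
We prove by induction that
$$\mathbb Q_{s_{l+1}}F_l\le\mathbb E^{B_l}_{s_{l+1}}g_l\quad\text{on }R\cap R'.\tag{3.2}$$
The case $l=r$ is the lemma. For $l=0$ there is equality, because all $d_j\le s_1$ and so $\mathbb Q_{s_1}=\mathbb E^{[n]}_{s_1}$.

Let $l\ge1$. By Hölder's inequality, Lemma 5 and the induction hypothesis,
$$\mathbb Q_{s_l}F_l\le\phi_{B_l,s_l}^{1-\gamma_l}\big(\mathbb E_{s_l}^{B_{l-1}}g_{l-1}\big)^{\gamma_l}=\phi_{B_l,s_l}Y_{l,s_l}^{\gamma_l}=\mathbb E^{B_l}_{s_l}\big(\phi_{B_l}Y_{l,s_l}^{\gamma_l}\big)\le\mathbb E^{B_l}_{s_l}g_l.$$
The second equality uses (3.1) and the fact that $Y_{l,s_l}$ does not depend on the digits being averaged.

Now $d_j\ge s_l$ on $A_l$ and $d_j\le s_{l+1}$ on $B_l$. Therefore $\mathbb E^{B_l}_{s_{l+1}}$ averages within $R\cap R'$, and $\mathbb E^{B_l}_{s_{l+1}}\mathbb Q_{s_l}=\mathbb Q_{s_{l+1}}$. Applying $\mathbb E^{B_l}_{s_{l+1}}$ to the last display gives (3.2). ∎

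The *order type* of $d\in\mathbb R^n$ is the array $(\operatorname{sgn}(d_i-d_j))_{i,j}$. Let $W\ni\mathbf 1$ be a $k$-dimensional subspace realizing the same set of order types as $U$. For each of these types, choose a vector $\omega\in W\cap(0,1)^n$ of that type. This is possible because $\mathbf 1\in W$.

One could take $W=U$. However, there are only finitely many sets of order types, so we can make these choices once and for all. Then $\omega$ ranges over a finite list depending only on $n$.

**Lemma 7.** Let $\omega$ be the chosen vector with the order type of $u'-u$, and put
$$\Pi_{R,R'}=\prod_j\phi_j^{1-\omega_j}(\phi_j')^{\omega_j}.$$
There are $\beta=\beta(n)\in(0,1)$ and functions $G_R\ge1$ on $R$, with $\langle G_R\rangle_R\lesssim_n1$, such that for all $R,R'$
$$\int_{R\cap R'}\Pi_{R,R'}\le\int_{R\cap R'}\big(G_R^\beta+G_{R'}^\beta\big).$$

*Proof.* Let $A=\{j:d_j>0\}$, $B=[n]\setminus A$ and $P=\phi'_A\phi_B$. By Lemma 5, $\mathbb Q_0P=1$.

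The entries of $\omega$ on $A$ exceed those on $B$. So there are $\alpha,\alpha'>0$, depending only on $\omega$ and $A$, such that
$$\alpha+\alpha'<1,\qquad1-\omega_j<\alpha\ \ (j\in A),\qquad\omega_j<\alpha'\ \ (j\in B).$$
By Hölder's inequality,
$$\mathbb Q_0\Pi_{R,R'}\le\Big[\mathbb Q_0\Big(P\prod_{j\in A}(\phi_j/\phi'_j)^{(1-\omega_j)/\alpha}\Big)\Big]^{\alpha}\Big[\mathbb Q_0\Big(P\prod_{j\in B}(\phi'_j/\phi_j)^{\omega_j/\alpha'}\Big)\Big]^{\alpha'}.$$
On $A$, the exponent $(1-\omega_j)/\alpha\in(0,1)$ is a strictly decreasing function of $d_j$. So Lemma 6 bounds the first bracket by a function $g$ attached to $R$. On $B$, the exponent $\omega_j/\alpha'\in(0,1)$ is a strictly decreasing function of $-d_j\ge0$. So Lemma 6, with the rectangles interchanged, bounds the second bracket by a function $g'$ attached to $R'$.

Only boundedly many chains $(A_l)$ and exponents $(\varepsilon_l)$ can occur. Let $G_R$ be $1$ plus the sum of all the corresponding functions on $R$. Let $\beta$ be the largest value of $\alpha+\alpha'$. Then $\mathbb Q_0\Pi_{R,R'}\le G_R^\beta+G_{R'}^\beta$ on $R\cap R'$. Integrating gives the lemma. ∎

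### 3.3. Counting labels

Let $\mathcal R$ be a finite family of our rectangles with $1\le\langle f\rangle_R\le2$. Choose $\mathcal S$ as in (2.2), and put $\Sigma=\sum_{\mathcal S}|R|$. By Lemma 7, Hölder's inequality and (2.2),
$$\sum_{R,R'\in\mathcal S}\int_{R\cap R'}\Pi_{R,R'}\le2\sum_R\int_RG_R^\beta H\le2\Big(\sum_R\int_RG_R\Big)^\beta\Big(\int H^{1+\frac1{1-\beta}}\Big)^{1-\beta}\lesssim\Sigma.\tag{3.3}$$

Let $\Gamma_R=\{x\in R:\phi_j(x)\ge1/(2n)\text{ for all }j\}$. By (3.1),
$$\int_{R\cap\{\phi_j<1/(2n)\}}f\le\frac{\langle f\rangle_R}{2n}\int_R\phi_{[n]\setminus\{j\}}=\frac1{2n}\int_Rf.$$
Hence $h=\sum_{\mathcal S}1_{\Gamma_R}$ satisfies $\int fh\ge\Sigma/2$.

Fix $x$, and put $\ell(x)=\log(e+f(x))$. If $x\in\Gamma_R$, let $\theta^R=(\log\phi_j(x))_j$. Its entries are at least $-\log 2n$, and their sum is within $\log2$ of $\log f(x)$. In particular, $|\theta^R|\lesssim\ell(x)$.

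Let $\pi$ be the orthogonal projection onto $W$. Since $\mathbf 1\in W$, we have $\pi\theta^R\cdot\mathbf 1=\theta^R\cdot\mathbf 1$. So all the labels $\pi\theta^R$ lie in the intersection of a $k$-dimensional ball of radius $O(\ell(x))$ with a slab of bounded width. Partition this set into $O(\ell(x)^{k-1})$ pieces of diameter at most $1$.

If $R$ and $R'$ have labels in the same piece, then, because $\omega\in W$,
$$\Pi_{R,R'}(x)=\frac{f(x)}{\langle f\rangle_R}\,e^{\omega\cdot(\theta^{R'}-\theta^R)}\ge\tfrac12e^{-\sqrt n}f(x).$$
By Cauchy–Schwarz there are $\gtrsim h(x)^2/\ell(x)^{k-1}$ such ordered pairs. So (3.3) gives $\int fh^2\ell^{1-k}\lesssim\Sigma$. Therefore
$$\Sigma\le2\int fh\lesssim\Big(\int f\ell^{k-1}\Big)^{1/2}\Sigma^{1/2},$$
and so
$$\Big|\bigcup\mathcal R\Big|\lesssim_n\int f\log^{k-1}(e+f).\tag{3.4}$$

Now take any step function $f$ and any finite family with $\langle f\rangle_R>1$. Add a constant $\epsilon>0$ to $f$ on the union of the family. For each $l\ge0$, apply (3.4) to $2^{-l}f$ and the rectangles with $2^l<\langle f\rangle_R\le2^{l+1}$. Sum over $l$ and let $\epsilon\to0$. This proves $(Z_k)$, with a constant depending only on $n$, when $V$ contains a strictly positive vector.

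Suppose next that $V=\mathbb Rv\oplus V'$, where $v\ne0$ has nonnegative entries. Each bounded subset of $V$ lies within distance $1$ of $\mathbb R(v+\epsilon\mathbf 1)+V'$ for small $\epsilon$. Since the constant is uniform, $M_V$ satisfies $(Z_k)$.

Finally, every $V$ is contained in $V+\mathbb R\mathbf 1$, which gives $(Z_{k+1})$. The sharpness assertions are proved in Section 6. ∎

## 4. Proof of Theorem 1

For monomials, the shapes lie in a translate of a subspace spanned by $k$ nonnegative vectors, so the upper bounds just proved apply.

For the semialgebraic case we use three standard facts [vdD]:

- Semialgebraic maps do not increase dimension.
- A semialgebraic subset of $\mathbb R^m$ of dimension less than $m$ lies in the zero set of a nonzero polynomial.
- A semialgebraic surjection has a semialgebraic section.

Write $\operatorname{Log}x=(-\log_2x_j)_j$. The next observation is in the spirit of Bergman [B].

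**Lemma 8.** A semialgebraic set $X\subset(0,\infty)^n$ of dimension at most $k$ is a finite union of semialgebraic sets $X_V$, where each $\operatorname{Log}X_V$ lies within bounded distance of a subspace $V$ of dimension at most $k$.

*Proof.* We may assume $k<n$. For each $J\subset[n]$ with $|J|=k+1$, some nonzero polynomial in $(x_j)_{j\in J}$ vanishes on $X$. At each point of $X$, its two largest terms are comparable in absolute value. So $C^{-1}\le x^{\gamma_J}\le C$ for one of finitely many nonzero integer vectors $\gamma_J$ supported in $J$.

Each choice of $(\gamma_J)_J$ defines a semialgebraic piece of $X$ whose logarithm lies within bounded distance of $V=\bigcap_J\gamma_J^\perp$. This subspace does not project onto any $\mathbb R^J$ with $|J|=k+1$. Hence $\dim V\le k$. ∎

Apply the lemma to the image of $\Phi=(\Phi_1,\dots,\Phi_n)$, and consider one piece $X_V$. If $V$ contains a nonzero nonnegative vector, Theorem 2 gives $(Z_k)$ for this piece.

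Otherwise, separating $V$ from the standard simplex gives $y\perp V$ with all $y_j>0$. Then $y\cdot a$ is bounded on $\operatorname{Log}X_V$. Consequently, any two coordinatewise comparable points of $\operatorname{Log}X_V$ are within a fixed distance of each other.

Choose, semialgebraically, one point of $\Phi^{-1}(X_V)$ on each ray from the origin that meets it. The image $Y$ of the chosen points under $\Phi$ has dimension at most $k-1$. Since $\Phi$ is monotone along rays, $\operatorname{Log}X_V$ lies within bounded distance of $\operatorname{Log}Y$. By Lemma 8, it lies within bounded distance of finitely many subspaces of dimension at most $k-1$. Each of these satisfies $(Z_k)$ by Theorem 2. This proves $(Z_k)$ for $M$.

For the distributional estimate, write $\mu=\mu(f)$ and note that $\mu\le\mathsf C\mu\le\mathsf C^k\mu$. Fix $t>0$ and let $\lambda=K\,\mathsf C^k\mu(t)$ with $K\ge1$. Then $\mu(s)\le\lambda$ for $s\ge t$, and $\mu(s)\le\lambda t/s$ for $s<t$. Applying $(Z_k)$ to $f1_{\{|f|>\lambda\}}$ gives
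$$|\{Mf>2\lambda\}|\lesssim\frac1\lambda\int_0^t\mu(s)\log^{k-1}(e+t/s)\,ds\lesssim\frac tK.$$
For a large fixed $K$, this yields $\mu(t,Mf)\le2\lambda$. ∎

## 5. The upper bound in Theorem 3

We attach to each point $x$ a grid with about $\log f(x)$ intervals in each direction. We then show that each occupied cell costs only a constant. The geometric input is the following lemma.

**Lemma 9.** Let $R=I_1\times\dots\times I_n$ be dyadic, let $f$ be a step function, and let $B\subset R$ satisfy $\int_Bf\ge\delta\int_Rf>0$. Assign to each $x\in B$, measurably and with finitely many values, a dyadic rectangle $R(x)=\prod_jI_j(x)$ with $x\in R(x)\subset R$.

Suppose that for every $x\in B$ and every $j$, along the line through $x$ in direction $j$, the mean of $f$ over $I_j(x)$ is at most twice its mean over $I_j$. Then
$$\Big|\bigcup_{x\in B}R(x)\Big|\ge c_n\delta^n|R|.$$

*Proof.* Normalize so that $|I_j|=1$ and $\int_Rf=1$. We first note that
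$$B^-\subset B,\quad I_n(x)\subset K\subset I_n\ \text{ for all }x\in B^-\quad\Longrightarrow\quad\int_{B^-}f\le2|K|.\tag{5.1}$$
Indeed, on each line in direction $n$, cover $B^-$ by the maximal intervals $I_n(x)$. They are disjoint and lie in $K$. Apply the hypothesis to each of them, and integrate over the lines. This also proves the lemma for $n=1$.

Let $n>1$. Call $y\in I_n$ *heavy* if the slice $\{x_n=y\}$ of $R$ has positive $f$-mass and $B$ carries at least a fraction $\delta/2$ of it. The heavy slices of $B$ have total mass at least $\delta/2$.

Within a heavy slice, the intervals $I_n(x)$ all contain $y$, so they form a chain. Let $K_y$ be a median of this chain. That is, each of the sets
$$B_y^+=\{x\in B:x_n=y,\ I_n(x)\supset K_y\},\qquad B_y^-=\{x\in B:x_n=y,\ I_n(x)\subset K_y\}$$
carries at least half of the mass of that slice of $B$. Put $K=\bigcup_yK_y$. Applying (5.1) to $\bigcup_yB_y^-$ gives $|K|\ge\delta/8$.

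By induction, applied to $f(\cdot,y)$ and $B_y^+$, the set $\Omega_y=\bigcup_{x\in B_y^+}\prod_{j<n}I_j(x)$ has measure at least $c_{n-1}(\delta/4)^{n-1}$. Moreover, $\Omega_y\times K_y\subset\bigcup_xR(x)$. So every slice of $\bigcup_xR(x)$ at a height in $K$ has at least this measure. Fubini's theorem finishes the proof. ∎

Write $\kappa=\kappa_\Lambda$. Merging consecutive intervals of a grid shows that
$$\kappa(sN)\le(3s)^n\kappa(N)\qquad(s,N\ge1).\tag{5.2}$$

**Proposition 10.** For finite $\Lambda\subset\mathbb Z^n$ and every step function $f$,
$$\int_{\{M^d_\Lambda f>1\}}M^d_\Lambda f\lesssim_n\int f\,\kappa(\log(e+f)).$$

*Proof.* Let $f$ be constant on dyadic cubes of side $2^{-L}$, where $L$ exceeds all coordinates of points of $\Lambda$. For integers $l\ge-n$, put
$$b_{j,l}(x)=\max\{i\le L:E_i^jf(x)\le2^l\}.$$
This is nondecreasing in $l$, and equals $L$ once $2^l\ge f(x)$. Taking these numbers as right endpoints of intervals, we obtain a grid at $x$ with $O(\log(e+f(x)))$ intervals in each direction.

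For $a\in\Lambda$, let $\tau(a,x)$ be the upper corner of the cell containing $a$. Then
$$E^j_{a_j}f(x)\ge2^{-n}\quad\Longrightarrow\quad E^j_{\tau_j(a,x)}f(x)\le2E^j_{a_j}f(x).\tag{5.3}$$
Indeed, $b_{j,l}(x)\ge a_j$ for $l=\lceil\log_2E^j_{a_j}f(x)\rceil$, so $\tau_j(a,x)=b_{j,l'}(x)$ for some $l'\le l$.

Let $\mathcal C(x)=\{\tau(a,x):a\in\Lambda\}$, and define
$$G=\sum_{b\in\mathbb Z^n}E_b\big(f\,1_{\{x:\,b\in\mathcal C(x)\}}\big).$$
By (5.2),
$$\int G=\int f\,\#\mathcal C\lesssim\int f\,\kappa(\log(e+f)).$$

Fix a dyadic rectangle $R$ of shape $a\in\Lambda$ with $\langle f\rangle_R>1$. We claim that $D=\{y\in R:G(y)>\langle f\rangle_R/16\}$ satisfies $|D|\gtrsim|R|$.

Let $B$ be the set of $x\in R$ with $E^j_{a_j}f(x)\ge2^{-n}$ for all $j$. Then
$$\int_{R\setminus B}f\le n2^{-n}|R|\le\tfrac12\int_Rf.$$
For $x\in B$, let $R(x)\subset R$ be the dyadic rectangle of shape $\tau(a,x)$ containing $x$. The definition of $G$ gives
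$$G(y)\ge\int_Bf(x)\frac{1_{R(x)}(y)}{|R(x)|}\,dx.$$
Integrating over $R\setminus D$, we obtain
$$\int_Bf(x)\frac{|R(x)\setminus D|}{|R(x)|}\,dx\le\frac1{16}\int_Rf.$$
So $B'=\{x\in B:|R(x)\cap D|\ge|R(x)|/2\}$ carries at least $3/8$ of $\int_Rf$. By (5.3), Lemma 9 applies to $B'$. Together with (2.1), it gives
$$|R|\lesssim\Big|\bigcup_{x\in B'}R(x)\Big|\lesssim|D|,$$
as claimed.

It follows that $\langle f\rangle_R\lesssim\langle G^{1/2}\rangle_R^2$. Hence $M^d_\Lambda f\lesssim(M_sG^{1/2})^2$ on $\{M^d_\Lambda f>1\}$. The $L^2$ bound for $M_s$ completes the proof. ∎

Write $M=M^d_\Lambda$ and $f^\lambda=f1_{\{f>\lambda/2\}}$. On $\{Mf>\lambda\}$ we have $Mf\le2Mf^\lambda$. Apply the proposition to $2f^\lambda/\lambda$, and substitute $\lambda=2f(x)e^{-s}$:
$$\|Mf\|_p^p=(p-1)\int_0^\infty\lambda^{p-2}\int_{\{Mf>\lambda\}}Mf\,dx\,d\lambda\lesssim\|f\|_p^p\,(p-1)\int_0^\infty e^{-(p-1)s}\kappa(2+s)\,ds.$$
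Since $2+s\le p'(1+(p-1)s)$, (5.2) bounds the right side by $C_n\kappa(p')\|f\|_p^p$. As $\kappa\ge1$, we conclude that $\|M_\Lambda\|_{L^p\to L^p}\lesssim_n\kappa(p')$.

## 6. Integrality and lower bounds

### 6.1. The exponent is an integer

We adapt the block argument of Marcus–Tardos [MT] and Klazar–Marcus [KM]. Fix $q\ge2$. Call $Z\subset\mathbb Z^n$ *$r$-thin* if no projection of $Z$ to $r+1$ coordinates meets $q^{r+1}$ cells of a $q$-grid. Let $e_{n,r}(N)$ be the largest size of an $r$-thin subset of $[N]^n$.

**Lemma 11.** For $0\le r\le n$, we have $e_{n,r}(N)\le C(n,q)N^r$.

*Proof.* We use induction on $r$. If $r=0$, each coordinate takes fewer than $q$ values, so $e_{n,0}(N)\le q^n$.

Let $r\ge1$ and $t=2q^n$. It suffices to treat powers $N$ of $t$. Let $Z\subset[N]^n$ be $r$-thin, and divide $[N]^n$ into cubical blocks of side $t$. The occupied blocks form an $r$-thin subset of $[N/t]^n$. Call a block *$j$-wide* if the points of $Z$ in it have at least $q$ different $j$-th coordinates. A block that is wide in no direction contains at most $q^n$ points of $Z$.

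Fix $j$, one of the $N/t$ layers of blocks perpendicular to the $j$-th axis, and a set $Y$ of $q$ values of the $j$-th coordinate in that layer. Consider the blocks of the layer in which $Z$ attains every value in $Y$. They form an $(r-1)$-thin subset of $[N/t]^{n-1}$. Indeed, a fully occupied grid in $r$ coordinates, together with a partition of the $j$-th axis separating the points of $Y$, would give a fully occupied grid for $Z$ in $r+1$ coordinates.

Consequently,
$$e_{n,r}(N)\le q^ne_{n,r}(N/t)+t^n\,n\,\frac Nt\binom tq\,e_{n-1,r-1}(N/t)\le q^ne_{n,r}(N/t)+CN^r.$$
Since $q^nt^{-r}\le1/2$, iteration proves the lemma. ∎

If $\Lambda$ has rank $r$, then $\Lambda^\flat$ is $r$-thin for some $q$. So is the set of cells it occupies in any grid. Hence
$$\lfloor N\rfloor^r\le\kappa_\Lambda(N)\lesssim_\Lambda N^r.$$
With Proposition 10, this also gives $(Z_{r+1})$.

A subspace $V$ of dimension $k$ has rank $k$. Indeed, it projects onto some $\mathbb R^J$ with $|J|=k$, and $nN$ hyperplanes cut it into $O(N^k)$ pieces.

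### 6.2. Test functions

We use sets defined by binary digits, as in [St2]. Given an $N$-grid, let $X_j$ be the set of finite left endpoints of its intervals in direction $j$. Index the cell containing $\lfloor a\rfloor$ by $c=c(a)$, where $c_j=\#\{i\in X_j:i\le a_j\}$. Put $|c|=\sum_jc_j$.

Choose one $a\in\Lambda$ for each occupied cell. Let $Q$ be a dyadic cube much larger than all the scales involved. Let $F\subset Q$ be the set where all the digits $(j,i)$ with $i\in X_j$ vanish. Let $S_c\subset Q$ be the set where, for each $j$, the first $c_j$ of these digits vanish and the next one, if there is one, does not.

The sets $S_c$ are disjoint. On $S_{c(a)}$, the function $E_a1_F$ equals $\lambda_c=2^{|c|}|F|/|Q|$. Moreover,
$$\lambda_c\ge2^{-nN},\qquad\lambda_c|S_c|\ge2^{-n}|F|.\tag{6.1}$$

Take $N=p'$ and an extremal grid. Since $N(p-1)\le2$, (6.1) gives $\|M^d_\Lambda1_F\|_p^p\ge2^{-3n}\kappa(p')|F|$. Also $\kappa(p')^{1/p'}\le(p')^{n/p'}\lesssim_n1$. Hence $\|M_\Lambda\|_{L^p\to L^p}\gtrsim_n\kappa(p')$.

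Now suppose that $M^d_\Lambda$ satisfies the weak estimate with a nondecreasing factor $w$. If $m$ occupied cells have the same value of $|c|$, test the estimate on $1_F$ at height $\lambda_c/2$. By (6.1),
$$w(2^{nN+1})\gtrsim m.\tag{6.2}$$
By pigeonholing, we may take $m\ge\kappa(N)/(nN)\gtrsim N^{r-1}$. So $M_\Lambda$ is no better than $(Z_r)$. This completes the proofs of Theorem 3 and of part 1 of Theorem 2.

For part 2, choose $y\perp V$ with $0<y_j\le1$. For a large integer $K$, take
$$X_j=\{i\in(-K,K]:\lfloor y_ji\rfloor>\lfloor y_j(i-1)\rfloor\}.$$
For $a\in V\cap[-K,K]^n$, we have $c_j(a)=y_j(a_j+K)+O(1)$. These points therefore occupy $\gtrsim_VK^k$ cells, all with $|c|=K\sum_jy_j+O(1)$. So (6.2) holds with $N=2K+1$ and $m\gtrsim K^k$. Hence $M_V$ is no better than $(Z_{k+1})$. ∎

## 7. Proof of Theorem 4

We need the following classical inequality with a constant that is uniform as $p\to1$. We recall the Fefferman–Garsia duality argument that gives this.

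**Lemma 12.** Let $(F_b)_{b\in\mathbb Z^J}$ be finitely many Schwartz functions, where $F_b$ has spectrum in $\{2^{b_j-1}\le|\xi_j|\le2^{b_j+2},\ j\in J\}$. Then, uniformly for $1<p\le3/2$,
$$\Big\|\sum_bF_b\Big\|_p\lesssim\Big\|\Big(\sum_b|F_b|^2\Big)^{1/2}\Big\|_p.$$

*Proof.* By Khintchine's inequality, applied in one variable at a time, it suffices to work on $\mathbb R$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator. On each dyadic interval of length $2^{-b}$, let $u_b$ be the supremum of $|F_b|$ over that interval. Put $s_b=(\sum_{i\le b}u_i^2)^{1/2}$ and $s=s_\infty$.

Peetre's inequality gives $u_b\lesssim(\mathcal M|F_b|^{1/2})^2$. The Fefferman–Stein bound for $\mathcal M$ on $L^{2p}(\ell^4)$ then gives $\|s\|_p\lesssim\|(\sum|F_b|^2)^{1/2}\|_p$, uniformly in our range. See [T, Ch. 1] for both results.

Let $\|g\|_{p'}=1$, and let $g_b$ be smooth Littlewood–Paley pieces of $g$ with $\int F_bg=\int F_bg_b$. We have the usual Carleson estimate
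$$E_b\sum_{i\ge b}|g_i|^2\lesssim\mathcal M(|g|^2),$$
by Plancherel on the triple of the interval and kernel decay outside it. Cauchy–Schwarz gives
$$\Big|\int g\sum_bF_b\Big|^2\le\Big(\int\sum_bu_b^2s_b^{p-2}\Big)\Big(\int\sum_b|g_b|^2s_b^{2-p}\Big).$$
The first factor is at most $2\|s\|_p^p$. By summation by parts, the second equals
$$\int\sum_b\big(s_b^{2-p}-s_{b-1}^{2-p}\big)E_b\sum_{i\ge b}|g_i|^2\lesssim\int s^{2-p}\mathcal M(|g|^2)\lesssim\|s\|_p^{2-p}.$$
The last step is uniform because $p'/2\ge3/2$. ∎

**Reduction.** The series defining the symbol converges absolutely and boundedly. So it suffices to bound finite sums uniformly, with one basic set $J$. By duality and interpolation, we may assume $1<p\le3/2$.

Decompose $\xi^J\eta_{m,J}$ smoothly into pieces on which $1+|\xi|\approx2^l$ and $|\xi_j|\approx2^{l-r_j}$ for $j\in J$, where $l,r_j\ge0$. After rescaling, each piece has size $O(2^{-l-\sum r_j})$ in every $C^N$ norm. These sizes are summable, and the rescaling does not depend on $m$. We may therefore assume that the $\sigma_m$ are bounded in $C^\infty$ and supported in
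$$\{|\xi|\le C,\ \ 1/2\le|\xi_j|\le2\text{ for }j\in J\}.$$

After splitting the sum into boundedly many parts, we may also assume that the vectors $b(m)=(\lfloor(Am)_j\rfloor)_{j\in J}$ are distinct. Write $Tf=\sum_mF_m$, where $F_m=\sigma_m(2^{-Am}D)f$. By linearity and density, we may take $f$ to be a finite positive combination of Gaussians. This justifies the integrations by parts below.

**A weighted square function.** We use the Bellman function $w^2u^{p-2}$, familiar from work of Nazarov and Treil. Dyadic weighted square functions play a similar role in [M].

Let $u>0$ and $w$ be real solutions of the heat equation in one variable, and put $z=wu_x/u$. Then
$$-\frac d{dt}\int w^2u^{p-2}=\int u^{p-2}\big[2w_x^2-4(2-p)w_xz+(2-p)(3-p)z^2\big].$$
The minimum of the bracket over $z$ is $\frac{2(p-1)}{3-p}w_x^2\ge(p-1)w_x^2$. Hence
$$\int_0^\infty\!\!\int w_x^2u^{p-2}\,dx\,dt\le\frac1{p-1}\int w^2u^{p-2}\,dx\,\Big|_{t=0}.$$
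Let $\mathcal H_t=\prod_{j\in J}e^{t_j\partial_j^2}$ and $\partial_J=\prod_{j\in J}\partial_j$. Applying the last inequality in each variable of $J$ gives
$$\int_{(0,\infty)^J}\int|\partial_J\mathcal H_tf|^2(\mathcal H_tf)^{p-2}\,dx\,dt\le(p')^k\|f\|_p^p.$$

The boxes $\prod_{j\in J}[4^{-b_j(m)},2\cdot4^{-b_j(m)}]$ are disjoint. In each one, choose a point $t(m)$ at which the inner integral is at most its mean over the box. Put $U_m=\mathcal H_{t(m)}f$ and $D_m=2^{-\sum_jb_j(m)}\partial_JU_m$. Then
$$\sum_m\int D_m^2U_m^{p-2}\le(p')^k\|f\|_p^p.\tag{7.1}$$

**The norm bound.** By the support condition on $\sigma_m$, we can write $F_m=K_m*D_m$. Here the $K_m$ are $L^1$-normalized dilates, to shape $Am$, of a bounded family of Schwartz functions. In particular,
$$|K_m|*U_m\lesssim f^*:=\sum_{l\ge0}2^{-l}M_{V-l\mathbf 1}f.$$
Since $V$ has rank $k$, Theorem 3 gives $\|f^*\|_p\lesssim(p')^k\|f\|_p$.

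By the Cauchy–Schwarz and Jensen inequalities,
$$|F_m|^2\lesssim(f^*)^{2-p}\,\big(|K_m|*(D_m^2U_m^{p-2})\big).$$
Lemma 12, Hölder's inequality and (7.1) now give
$$\|Tf\|_p\lesssim\|f^*\|_p^{1-p/2}\big((p')^k\|f\|_p^p\big)^{1/2}\lesssim(p')^k\|f\|_p.$$

**Optimality.** Fix a basic set $J$, and let every $\sigma_m$ be the Fourier transform of $x^Je^{-|x|^2}$. Let $g$ be the indicator of $[-2^{CN},0]^n$, with $C=C(A)$ large. On $[0,2^{-CN}]^n$, every term of $Tg$ is nonnegative, and the terms with $|m|\le N$ are $\gtrsim1$. Thus $\|T\|_{L^p\to L^p}\gtrsim N^k2^{-2CnN/p}$. Take $N=p$.

**The distributional estimate.** Suppose that $|f|\le1_E$ and $|E|=s$. Then
$$\int_0^t\mu(Tf)\le\|T\|_{L^p\to L^p}\,s^{1/p}t^{1/p'}.$$
Choose $p'=2+\log(t/s)$ if $t\ge s$, and $p=2+\log(s/t)$ otherwise. This gives
$$\int_0^t\mu(Tf)\lesssim\min(s,t)\big(1+|\log(t/s)|\big)^k\lesssim\int_0^t(\mathsf C^k+\mathsf C^{*k})1_{(0,s)}\le\int_0^t\mathsf S^k1_{(0,s)}.$$
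The left side is a seminorm in $f$. The general case follows by integrating over the level sets, using
$$f=\int_0^\infty(\operatorname{sgn}f)1_{\{|f|>\lambda\}}\,d\lambda,\qquad\mu(f)=\int_0^\infty1_{(0,|\{|f|>\lambda\}|)}\,d\lambda.\qquad∎$$
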